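# The central limit theorem for zeros of random trigonometric polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random trigonometric polynomial of degree $n$ with i.i.d. coefficients of mean zero and variance one. We prove that its number of real zeros satisfies a central limit theorem at scale $\sqrt n$ if and only if the coefficients have a finite fourth moment. No density or symmetry is needed. For regularly varying heavier tails we obtain stable limits. The same results hold for cosine polynomials and for orthogonal polynomials in the bulk. We also prove the central limit theorem for nodal volumes on tori of every dimension, where the fluctuation splits into a universal Gaussian part and an independent quadratic statistic of the coefficients.

## 1. Introduction

Throughout, $\xi_1,\xi_2,\dots$ are independent copies of a real variable $\xi$ with mean $0$ and variance $1$. We put $\mu=\mathbb E\xi^4\in[1,\infty]$. We consider three models, each with $m$ coefficients and a fixed interval $\Theta$ of relative length $\ell>0$.

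- **(T)** $f_n(\theta)=\sum_{k=1}^n(\xi_{2k-1}\cos k\theta+\xi_{2k}\sin k\theta)$, with $m=2n$, $\Theta\subset[0,2\pi]$ and $\ell=|\Theta|/2\pi$.
- **(C)** $f_n(\theta)=\sum_{k=1}^n\xi_k\cos k\theta$, with $m=n$, $\Theta\subset[0,\pi]$ and $\ell=|\Theta|/\pi$.
- **(O)** $f_n(\theta)=\sum_{k=0}^n\xi_{k+1}p_k(\cos\theta)$, with $m=n+1$ and $\ell=|\Theta|/\pi$.

In (O), the $p_k$ are the orthonormal polynomials of a measure on $[-1,1]$. The interval $\Theta$ is compact and lies in the interior of a compact interval $\Theta'\subset(0,\pi)$. We assume that the measure dominates a positive multiple of Lebesgue measure on $\cos\Theta'$. We also assume the Szegő asymptotics $p_k(\cos\theta)=a(\theta)\cos(k\theta+\phi(\theta))+o(1)$ uniformly on $\Theta'$, with $a>0$ and $\phi$ continuous. All Jacobi polynomials qualify [Sz, Theorem 8.21.8].

Let $N_n$ be the number of distinct zeros of $f_n$ in $\Theta$, with $N_n=0$ if $f_n\equiv0$. Let $\bar N_n$ be its mean for Gaussian coefficients.

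### Previous results

For (T) on the whole circle with Gaussian coefficients, Granville and Wigman [GW] proved a central limit theorem (CLT) and $\operatorname{Var}N_n\sim c_Gn$, where $c_G\approx0.558$. See [AL] for another proof. The Gaussian CLTs for (C) and (O) are in [ADL] and [DNNP].

Bally, Caramellino and Poly [BCP] discovered that the variance in (T) depends on $\mu$. They assumed a Doeblin condition and moments of all orders. Do, H. Nguyen and O. Nguyen [DNN] obtained the whole-circle constant $c_G+\frac2{15}(\mu-3)$ assuming only a moment of sufficiently large order. Kawada [K] proved a similar variance formula for the zeros of Kac polynomials in the unit disc. For non-Gaussian nodal volumes in higher dimension, the mean is treated in [KSW].

CLTs for non-Gaussian coefficients are known for Kac-type polynomials [M, NV] and for Weyl polynomials [AN]. In those models, distant regions depend on essentially disjoint sets of coefficients. In (T), (C) and (O), every coefficient affects every region. Angst and Poly [AP] proved a CLT for integrals of continuous functions of a trigonometric polynomial, with symmetric coefficients having six moments, but their result does not cover zeros.

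The CLT for zeros is stated by Aguirre and Nguyen as a conjecture for subgaussian coefficients [AN, Conjecture 1.2]. They suggest that $2+\varepsilon$ moments might suffice.

### New results

**Theorem 1.** Suppose $\mu<\infty$. In each of (T), (C) and (O), the constant $\sigma^2=\frac12c_G\ell+\frac1{15}(\mu-3)\ell^2$ is positive, and
$$\mathbb EN_n=\bar N_n+o(\sqrt n),\qquad \operatorname{Var}N_n\sim\sigma^2m,\qquad \frac{N_n-\mathbb EN_n}{\sqrt m}\Rightarrow\mathcal N(0,\sigma^2).$$

In particular, for (T) on the whole circle,
$$\frac{N_n-2n/\sqrt3}{\sqrt n}\Rightarrow\mathcal N\Big(0,\ c_G+\tfrac2{15}(\mu-3)\Big).$$
This proves the conjecture for trigonometric polynomials, including random signs. For orthogonal polynomials it proves the bulk version; we do not treat the edges. The moment condition is optimal.

**Theorem 2.** Suppose $\mu=\infty$. In each model the following hold.

(a) There are no constants $z_n$ for which $(N_n-z_n)/\sqrt n$ is tight.

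(b) Suppose $\tilde b_m^{-1}\sum_{k\le m}(\xi_k^2-1)\Rightarrow L_1$, where $L$ is a nondegenerate $\alpha$-stable Lévy process and $1<\alpha\le2$. Then
$$\frac{N_n-\bar N_n}{\tilde b_m}\Rightarrow\frac{\ell}{2\sqrt3}\int_0^1(3x^2-1)\,dL_x .$$

By convergence of types, no moment of order less than four implies a CLT, whatever the normalization. So $2+\varepsilon$ moments do not suffice.

Now let $D\ge1$. On $(\mathbb R/2\pi\mathbb Z)^D$ put
$$f_n(x)=\sum(\xi_k\cos k\cdot x+\xi_k'\sin k\cdot x).$$
The sum takes one $k$ from each pair $\pm k\in\mathbb Z^D$ with $0<|k|\le n$, and the $m$ coefficients are independent copies of $\xi$. Let $\mathcal V_n=\mathcal H^{D-1}\{f_n=0\}$, and let $\bar{\mathcal V}_n$ be its Gaussian mean. Let $\lambda_n^2$ be the average of $|k|^2$. Rice's formula, applied to the empirical spectrum of $f_n$, predicts the value
$$\mathcal R_n=\bar{\mathcal V}_n\,\frac{\|\nabla f_n\|_2}{\lambda_n\|f_n\|_2}.$$
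We set $\mathcal V_n=\mathcal R_n=0$ if $f_n\equiv0$.

**Theorem 3.** There is $s_D>0$, depending only on $D$, such that whenever $\mu<\infty$,
$$\frac{\sqrt m}{\bar{\mathcal V}_n}\big(\mathcal V_n-\mathcal R_n,\ \mathcal R_n-\bar{\mathcal V}_n\big)\Rightarrow\mathcal N(0,s_D^2)\otimes\mathcal N\Big(0,\frac{\mu-1}{D(D+4)}\Big).$$
Moreover, $m\operatorname{Var}\mathcal V_n/\bar{\mathcal V}_n^2$ converges to the sum of these two variances. If $\mu=\infty$, then $\sqrt m(\mathcal V_n-z_n)/\bar{\mathcal V}_n$ is not tight for any constants $z_n$.

For $D=1$ this gives
$$\frac{N_n-2\|f_n'\|_2/\|f_n\|_2}{\sqrt n}\Rightarrow\mathcal N\big(0,c_G-\tfrac4{15}\big)$$
for every law with four moments. Thus the non-universality found in [BCP] is carried entirely by $\|f_n'\|_2/\|f_n\|_2$.

### Method

We approximate the zero count in $L^2$ by a smooth function of the coefficients, and then use Lindeberg replacement. A scheme of this kind is used for variances in [K].

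The difficulty lies in the Fourier modes of Kac's formula above $\sqrt m$, where characteristic functions of discrete laws need not be small. The papers [DNN, K] handle these modes by Diophantine arguments. We instead show that resonances are rare on average over position and frequency (Lemma 3). This adapts Esseen's observation that the peaks of a characteristic function are separated [E1]. It uses no arithmetic, so it applies to general bases and in every dimension.

## 2. The general theorem

Fix $D\ge1$ and $C_0\ge1$. Let $m$ run through an increasing sequence of integers whose consecutive ratios tend to $1$. For each $m$ we are given:

- real functions $e_1,\dots,e_m$ on $\mathbb R^D$;
- a union $\Omega$ of at most $C_0m$ unit lattice cubes, called *cells*;
- a smooth weight $w$, supported at distance at least $1$ from $\Omega^c$, whose derivatives of orders $0,\dots,20$ are bounded by $C_0$.

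For $x\in\mathbb R^m$ put
$$P_x=m^{-1/2}\sum_kx_ke_k,\qquad Z(x)=\int_{\{P_x=0\}}w\,d\mathcal H^{D-1},$$
with $Z(x)=0$ if $P_x\equiv0$. We write $P$ and $Z$ when $x=(\xi_k)$. The letter $G$ denotes a standard Gaussian vector. We assume the following.

- **(H1)** Each $e_k$ is entire, and $|e_k(t+z)|\le C_0e^{C_0|z|}$ for $t\in\Omega$ and $z\in\mathbb C^D$.
- **(H2)** $\int_\Omega(P_x^2+|\nabla P_x|^2)\le C_0|x|^2$ for all $x$.
- **(H3)** For $t\in\Omega$ and each unit vector $\nu$, the covariance matrix of $(\partial_\nu^jP(t))_{0\le j\le D+20}$ is at least $C_0^{-1}\mathrm{Id}$.
- **(H4)** $\mathcal H^{D-1}(\Omega\cap\{P_x=0\})\le C_0m$ whenever $P_x\not\equiv0$.

Let $B_k=m^{-1/2}(e_k,\nabla e_k)$, and let $\gamma_t$ be the density of $(P_G(t),\nabla P_G(t))$. Define
$$c_k=\frac12\int w(t)\int_{\mathbb R^D}|y|\,\nabla^2\gamma_t(0,y)[B_k(t),B_k(t)]\,dy\,dt,\qquad v_m=\frac{\operatorname{Var}Z(G)-2\sum c_k^2}{m}.$$
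The $c_k$ are uniformly bounded. Finally, put $h(K)=\mathbb E\min(|\xi/K|^4,|\xi/K|)$.

**Theorem 4.** (a) Let $\mu<\infty$, and let $d_k=d_{k,m}$ be uniformly bounded. Put
$$W=\frac{Z-\mathbb EZ(G)+\sum d_k(\xi_k^2-1)}{\sqrt m},\qquad \sigma_m^2=v_m+\frac{\mu-1}m\sum(c_k+d_k)^2 .$$
Then $\sigma_m^2=O(1)$, $\mathbb EW\to0$ and $\operatorname{Var}W-\sigma_m^2\to0$. For every real $\lambda$,
$$\mathbb Ee^{i\lambda W}-e^{-\lambda^2\sigma_m^2/2}\to0 .$$

(b) Let $\mu=\infty$, and define $b_m$ by $m\,h(\sqrt{b_m})=1$. Let $\bar c_k$ be uniformly bounded, with $\sum(c_k-\bar c_k)^2=o(m)$ and $\sum\bar c_k=O(1)$. Then
$$b_m^{-1}\Big(Z-\mathbb EZ(G)-\sum\bar c_k(\xi_k^2-1)\Big)\to0\quad\text{in probability}.$$
If also $\liminf m^{-1}\sum\bar c_k^2>0$, then $(Z-z_m)/\sqrt m$ is not tight for any constants $z_m$.

Sections 3–7 prove Theorem 4. Section 8 deduces Theorems 1–3.

## 3. Preliminaries

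In Sections 3–5, unless stated otherwise, we work with truncated coefficients.

> **(B)** The law of $\xi$ may depend on $m$. It has mean $0$ and variance $1$, $\|\xi\|_\infty=o(\sqrt m)$, and the variables $\xi^2$ are uniformly integrable.

Then $1\le\mu=o(m)$, and $\mu_3=\mathbb E\xi^3$ satisfies $|\mu_3|\le\sqrt\mu$. Constants may depend on $D$, $C_0$ and the modulus of uniform integrability. We always take $m$ large.

Fix a unit vector $\nu$. A prime on $P$ or $e_k$ denotes $\partial_\nu$, and all lines and segments are parallel to $\nu$. A *chord* is the intersection of such a line with a cell. All estimates are uniform in $\nu$. Put
$$A_k=m^{-1/2}(e_k,e_k'),\qquad X_t=(P(t),P'(t))=\sum\xi_kA_k(t),\qquad M=\log^2m .$$

**Characteristic functions.** Let $\varphi(z)=\mathbb Ee^{iz\xi}$ and $\psi=\log\varphi$. If $|\operatorname{Im}z|\le C/\sqrt m$, then $|e^{iz\xi}|\le2$, and
$$\varphi(z)=1-z^2/2+O\big(|z|^2\,\mathbb E\,\xi^2\min(1,|z\xi|)\big).$$
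Uniform integrability and a fourth-order Taylor expansion therefore give $c_0>0$ such that, for these $z$ with $|z|\le c_0$,
$$|\psi(z)+z^2/2|\le|z|^2/4,\qquad \psi(z)=-z^2/2-i\mu_3z^3/6+O(\mu|z|^4).\tag{1}$$

Esseen's inequality [E2] states that a random vector $Y\in\mathbb R^d$ satisfies $\mathbb P(|Y-y|\le r)\le Cr^d\int_{|\omega|\le c/r}|\mathbb Ee^{i\omega\cdot Y}|\,d\omega$, where $C=C(c,d)$. Suppose $Y=\sum\xi_ky_k$, with $|y_k|\le C/\sqrt m$ and $\operatorname{Cov}Y\ge c\,\mathrm{Id}$. Then (1) gives
$$\sup_y\mathbb P(|Y-y|\le r)\le C(r+m^{-1/2})^d.\tag{2}$$
This uses only the first part of (1) for real $z$. So it also holds for any fixed law of variance one.

**Near and far cells.** By duality, (H2) gives
$$\sum_k\Big(\int_\Omega g\cdot B_k\Big)^2\le C_0\int_\Omega|g|^2,\tag{3}$$
and the same holds with $A_k$. Let $\rho(s,t)$ be the operator norm of $\operatorname{Cov}(X_s,X_t)$. Applying (H2) to each coordinate of $(A_k(s))_k$ gives
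$$\int_\Omega\rho(s,t)^2\,dt\le C\qquad(s\in\Omega).\tag{4}$$

Call two cells $I,I'$ *far* if $\rho\le1/(2C_0)$ on $I\times I'$, and *near* otherwise. Since $\rho$ is uniformly Lipschitz, (4) shows that each cell has $O(1)$ near cells. For $s,t$ in far cells, the covariance matrix of $(X_s,X_t)\in\mathbb R^4$ is at least $(2C_0)^{-1}\mathrm{Id}$.

**Lemma 1.** (a) Fix $L\ge1$. Let $N$ count, with multiplicity, the zeros of $P$ or of $P'$ on a given segment of length $L$ that meets $\Omega$. Then $\mathbb P(N\ge r)\le C(e^{-r}+m^{-10})$. This also holds for any fixed law of variance one.

(b) There is an event $\mathcal G$ of probability at least $1-m^{-8}$ on which:

- all derivatives of $P$ of order at most $D+21$ have norm at most $M$ on $\Omega$;
- $P'$ has at most $M$ zeros on every unit segment that meets $\Omega$.

*Proof.* (a) We use the interpolation argument of [BCP]. Let $f$ be $P$ or $P'$. By (H1) and Cauchy's estimate on circles of radius $r$, the $r$-th derivatives of the $e_k$ are at most $C^r$ on the segment. Sobolev's and Markov's inequalities then give $\sup|f^{(r)}|\le C_1^r$ outside an event of probability $e^{-r}$.

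If $f$ has $r$ zeros, Rolle's theorem and the interpolation remainder give
$$\sup|f^{(j)}|\le\frac{L^{r-j}}{(r-j)!}\sup|f^{(r)}|\qquad(j<r).\tag{5}$$
Apply (2) to $(f,\dots,f^{(19)})$ at a point of the segment in $\Omega$. For $r>20$ we obtain
$$\mathbb P(N\ge r)\le e^{-r}+C\big(C^r/(r-20)!+m^{-1/2}\big)^{20},$$
which proves (a).

(b) A derivative of fixed order at a point is a sum of independent, centred, uniformly bounded variables with bounded total variance. It therefore has a bounded exponential moment. By Sobolev's and Jensen's inequalities, so does a small multiple of its supremum on a cell. Hence the first property fails with probability at most $Cme^{-cM}$.

Suppose the first property holds and the second fails. Apply (5) to $f=P'$ with $r=\lceil M\rceil$, using the deterministic bound $|f^{(r)}|\le C^rm$. It shows that $P',\dots,P^{(D+20)}$ are all at most $m^{-1/2}$ in modulus at some point of $\Omega$. They are then $O(m^{-1/2})$ at a point of a fixed net of mesh $m^{-1/2}/M$. By (2), this has probability at most $Cm^{1+D/2}M^Dm^{-(D+20)/2}=CM^Dm^{-9}$. ∎

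## 4. Removing the high frequencies

Fix a smooth even function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\kappa_r$ be the function with Fourier transform $\chi(\cdot/r)$. Put
$$\Lambda=c_1\sqrt m,\qquad U=m^{0.52},\qquad V=m^{1/3},\qquad\delta=m^{-0.51},\qquad\beta=m^{-1/5}.$$
The small constant $c_1$ is fixed in Section 5.

For a measure $F$ on $\mathbb R^2$ let $\mathsf LF=F*(\kappa_\Lambda\otimes\kappa_V)$. For a function $F$ let $T(F)=\int w(t)F(X_t)\,dt$. Kac's integrand is the measure $F_0$ defined by $\langle F_0,g\rangle=\int|y|g(0,y)\,dy$.

Define
$$Z_\nu^y=\int_{\nu^\perp}\sum_{s:\,P(z+s\nu)=y}w(z+s\nu)\,dz,$$
with value $0$ if $P\equiv y$. Write $Z_\nu=Z_\nu^0$. Crofton's formula and (H4) give
$$Z=\alpha_D^{-1}\operatorname{avg}_\nu Z_\nu,\qquad|Z_\nu|\le Cm,\tag{6}$$
where the average is over the unit sphere and $\alpha_D=\operatorname{avg}_\nu|\nu_1|$. When $D=1$, simply $Z_\nu=Z$.

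**Proposition 2.** $\mathbb E|Z_\nu-T(\mathsf LF_0)|^2\le Cm^{0.99}$.

The main ingredient is the next lemma.

**Lemma 3.** Let $J,J'$ be chords of far cells, and fix $|v|,|v'|\le V$. Put
$$\Phi(u,s,u',t)=\mathbb E\exp i\big(uP(s)+vP'(s)+u'P(t)+v'P'(t)\big).$$
The integral of $|\Phi|$ over $s\in J$, $t\in J'$ and $\Lambda/2\le|u|,|u'|\le U$ is at most $Cm^{-0.91}$.

*Proof.* With $z=(u,s,u',t)$ we have $\Phi(z)=\prod_k\varphi(\theta_k(z))$, where
$$\theta_k(z)=m^{-1/2}\big(ue_k(s)+ve_k'(s)+u'e_k(t)+v'e_k'(t)\big).$$
As in [TV], define for $\theta\in\mathbb R^m$
$$\|\theta\|_\xi^2=\sum_k(1-|\varphi(\theta_k)|^2)=2\sum_k\mathbb E\sin^2\frac{\theta_k(\xi_1-\xi_2)}2 .$$
By Minkowski's inequality, $\|\cdot\|_\xi$ satisfies the triangle inequality. Also $|\Phi(z)|\le\exp(-\|\theta(z)\|_\xi^2/2)$. By (1), $\|\theta\|_\xi\ge c|\theta|$ whenever $\max|\theta_k|\le c_0$.

Cut the domain into boxes, with sides at most $c\sqrt m$ in $u,u'$ and at most $c\sqrt m/U$ in $s,t$. This needs $O(m^{0.08})$ boxes. If $c$ is small, each $\theta_k$ varies by at most $c_0$ on each box.

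Call $z$ *resonant* if $|\Phi(z)|\ge m^{-3}$. Two resonant points $z,\tilde z$ of the same box satisfy
$$|\theta(\tilde z)-\theta(z)|\le C\big(\|\theta(\tilde z)\|_\xi+\|\theta(z)\|_\xi\big)\le C\sqrt{\log m}.$$
Write $\Delta$ for the increments from $z$ to $\tilde z$, using arc length on the chords. The increment of $ue_k(s)+ve_k'(s)$ is
$$\Delta u\,e_k(s)+\tilde u\Delta s\,e_k'(s)+O\big(|\tilde u||\Delta s|^2+V|\Delta s|\big).$$
The error is $o(|\tilde u\Delta s|)$, because $\Delta s\to0$ and $V=o(|\tilde u|)$. The same expansion holds at $t$. Since $(X_s,X_t)$ is uniformly nondegenerate,
$$|\theta(\tilde z)-\theta(z)|\ge c\big(|\Delta u|+\sqrt m|\Delta s|+|\Delta u'|+\sqrt m|\Delta t|\big).$$

So the resonant part of each box has volume $O(m^{-1}\log^2m)$. The whole integral is at most $Cm^{-0.92}\log^2m+CU^2m^{-3}$. ∎

**Lemma 4.** Suppose $|f(x)|\le H\sqrt m(1+\sqrt m|x|)^{-2}$ and $|g(y)|\le Ca(1+|y|/b)^{-2}$, where $b\ge m^{-1/2}$.

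(a) We have
$$\mathbb E\Big(\int_\Omega|f(P)g(P')|\Big)^2\le CH^2a^2(m^2b^2+m^{3/2}b).$$

(b) Suppose also that $H\le Cm^{0.02}$, $|\hat f|\le C$ and $\|\hat g\|_1\le Ca$. Suppose $\hat f$ is supported in $\{\Lambda/2\le|u|\le U\}$ and $\hat g$ in $[-V,V]$. Then, for every deterministic weight $|\tilde w|\le C$,
$$\mathbb E\Big|\int_\Omega\tilde wf(P)g(P')\Big|^2\le Ca^2(m^{1.09}+m^{1.54}b).$$

*Proof.* Put $Y_t=f(P(t))g(P'(t))$. Sum (2) over a grid of cubes of side $m^{-1/2}$ in $\mathbb R^2$ or $\mathbb R^4$. This gives
$$\mathbb E|Y_t|^2\le CH^2a^2b\sqrt m,\qquad \mathbb E|Y_sY_t|\le CH^2a^2b^2\quad(s,t\text{ in far cells}).\tag{7}$$
There are $O(m)$ near pairs and $O(m^2)$ far pairs of cells, which proves (a).

For (b), treat the near pairs in the same way. For a far pair, write $f$ and $g$ as Fourier integrals and split both cells into chords. Lemma 3 bounds the contribution of the pair by $Ca^2m^{-0.91}$. ∎

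*Proof of Proposition 2.* A change of variables on each line gives
$$J_r:=\int w\,\kappa_r(P)|P'|=\int\kappa_r(y)Z_\nu^y\,dy .$$
We compare $Z_\nu$, $J_U$, $J_\Lambda$ and $T(\mathsf LF_0)$. All the quantities to be estimated are deterministically $O(m^3)$. Hence $\mathcal G^c$ contributes $o(1)$ to their second moments.

*Step 1: $Z_\nu$ and $J_U$.* Work on $\mathcal G$, and fix a line meeting the support of $w$. Let $y,y'\in[-\delta,\delta]$ be noncritical values of $P$ on this line. The weighted counts at these two levels differ by
$$\int w\operatorname{sgn}(P')\,d(1_{P>y}-1_{P>y'}).$$
Integrate by parts and let $y'\downarrow0$. The counts at levels $y$ and $0$ then differ by at most $C\int_{\operatorname{supp}w}1_{|P|\le\delta}+C\mathcal C$. Here $\mathcal C$ is the number of points of the line in $\operatorname{supp}w$ where $P'=0$ and $|P|\le\delta$. This term also covers the multiple zeros of $P$.

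Within distance $\sqrt\delta/M$ of each such point, $|P|\le2\delta$ and $|P'|\le\sqrt\delta$. These neighbourhoods lie in $\Omega$ and overlap at most $M$ times. So, integrating over the part of the line in $\Omega$,
$$\mathcal C\le M^2\delta^{-1/2}\int1\{|P|\le2\delta,\ |P'|\le\sqrt\delta\}.$$

Choose a Schwartz function $q\ge1_{[-2,2]}$ with $\hat q$ supported in $[-1,1]$. Put
$$q_\delta(x)=\delta^{-1}q(x/\delta),\qquad g_1(y)=\sqrt\delta\,q(y/\sqrt\delta),\qquad g_2(y)=\delta\,q(y/M).$$
Since $U\delta=m^{0.01}$, the supremum and the integral of $|\kappa_U|$ outside $[-\delta,\delta]$ decay faster than any power of $m$. Also $\int\kappa_U=1$. Integrating over lines and levels gives, on $\mathcal G$,
$$|Z_\nu-J_U|\le C+CM^2\int_\Omega q_\delta(P)\,(g_1+g_2)(P').$$

Split $q_\delta$ into $q_\delta*\kappa_\Lambda$ and a remainder. Lemma 4(a) applies to the first part with $H=O(1)$. Lemma 4(b) applies to the remainder. Take $(a,b)=(\sqrt\delta,\sqrt\delta)$ for $g_1$ and $(a,b)=(\delta,M)$ for $g_2$. The largest resulting term is $m^2\delta^2M^2$. Hence
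$$\mathbb E|Z_\nu-J_U|^2\le CM^6m^{0.98}.$$

*Step 2: $J_\Lambda$ and $T(\mathsf LF_0)$.* Let $g(y)$ be $|y|$ or $|y|\chi(y/\beta)$. In both cases $|\hat g^{(j)}(v)|\le C|v|^{-2-j}$ for $j\le2$ and $v\ne0$. Therefore
$$|g-g*\kappa_V|(y)\le CV^{-1}(1+V|y|)^{-2}.\tag{8}$$
Let $f$ be $\kappa_\Lambda$ or $\kappa_U$. By Lemma 4(a), replacing $g$ by $g*\kappa_V$ in $\int wf(P)g(P')$ costs $O(m^{0.71})$ in mean square. In particular, $\mathbb E|J_\Lambda-T(\mathsf LF_0)|^2\le Cm^{0.71}$.

*Step 3: $J_U$ and $J_\Lambda$.* Put $f=\kappa_U-\kappa_\Lambda$ and $g(y)=|y|\chi(y/\beta)$. Lemma 4(b) applies to $f$ and $g*\kappa_V$ with $a=b=\beta$. Together with Step 2, it gives
$$\mathbb E\Big|\int wf(P)g(P')\Big|^2\le Cm^{0.94}.$$

The rest of $J_U-J_\Lambda$ is $\int f(P)P'r_0$, where $r_0=w\operatorname{sgn}(P')(1-\chi(P'/\beta))$. Define $r_{j+1}=(\partial_\nu r_j)/P'$. These functions vanish where $|P'|<\beta/2$. By induction, $|r_j|\le C(M/\beta^2)^j$ on $\mathcal G$ for $j\le20$. For $|u|\ge\Lambda/2$, twenty integrations by parts give
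$$\Big|\int e^{iuP}P'r_0\Big|=|u|^{-20}\Big|\int e^{iuP}P'r_{20}\Big|\le CmM(Mm^{-1/10})^{20}.$$
Integrating against $\hat f$ gives $O(UM^{21}/m)=o(1)$. ∎

## 5. Approximation by smooth functionals

For a signed measure $F$ on $\mathbb R^2$ with $\int(1+|x|)^{-4}d|F|<\infty$, define
$$\|F\|_*=\sup\big\{|\langle F,g\rangle|:\ g\in C^1,\ |g|+|\nabla g|\le(1+|x|)^{-4}\big\}.$$
The next lemma shows that this weak norm controls all the long-range covariances.

**Lemma 5.** Let $F$ be even and let $f=\mathsf LF$. Write $X_t^G$ for $X_t$ with Gaussian coefficients. Then, for $t\in\Omega$,
$$|\mathbb Ef(X_t)-\mathbb Ef(X_t^G)|\le C\|F\|_*\,\mu/m.\tag{9}$$
Moreover, with $I$ ranging over cells,
$$\operatorname{Var}T(f)\le Cm\mu\|F\|_*^2+Cm\max_I\mathbb E\Big(\int_Iwf(X_t)\,dt\Big)^2.\tag{10}$$

*Proof.* With $\omega=(u,v)$, put
$$\mathcal Fg(x)=(2\pi)^{-2}\int e^{-i\omega\cdot x}\chi(u/\Lambda)\chi(v/V)g(\omega)\,d\omega .$$
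Let $\varphi_t$ be the characteristic function of $X_t$. For every multi-index $j$,
$$\mathbb E\,\partial^jf(X_t)=\langle F,\mathcal F((i\omega)^j\varphi_t)\rangle .$$
Similarly, $\mathbb Ef(X_s)f(X_t)=\langle F\otimes F,(\mathcal F\otimes\mathcal F)\varphi_{s,t}\rangle$, where $\varphi_{s,t}$ is the joint characteristic function.

Let $\mathcal D$ be the complex $1$-neighbourhood of $[-\Lambda,\Lambda]^2$. Suppose $g$ is holomorphic on $\mathcal D$ and $|g|\le e^{-c|\omega|^2}$. By Cauchy's estimates, $\mathcal Fg$ lies in a fixed bounded subset of the Schwartz space. Hence $|\langle F,\mathcal Fg\rangle|\le C\|F\|_*$. The same argument on $\mathcal D^2$ gives the bound $C\|F\|_*^2$ for $F\otimes F$.

For $\omega,\omega'\in\mathcal D$ put $a_k=\omega\cdot A_k(s)$, $b_k=\omega'\cdot A_k(t)$ and $R=1+|\omega|+|\omega'|$. Choose $c_1$ so that $|a_k|,|b_k|\le c_0/2$. By (1),
$$\operatorname{Re}\psi(z)\le-\tfrac14(\operatorname{Re}z)^2+\tfrac34(\operatorname{Im}z)^2 .$$
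It follows that $|\varphi_s(\omega)|\le Ce^{-c|\omega|^2}$, and that $|\varphi_{s,t}|\le Ce^{-cR^2}$ for far cells. In particular, $|\mathbb E\nabla^jf(X_t)|\le C\|F\|_*$ for $j\le2$.

We use the inequality $|e^{z+\Delta}-e^z(1+\Delta)|\le|\Delta|^2\max(|e^z|,|e^{z+\Delta}|)$. With (1), it gives
$$\varphi_s-\varphi_s^G=-\frac{i\mu_3}6\varphi_s^G\sum a_k^3+O\Big(\frac\mu me^{-c|\omega|^2}\Big).$$
The main term is odd, so it contributes nothing against the even measure $F$. This proves (9).

For far cells, put $\Delta=\sum_k[\psi(a_k+b_k)-\psi(a_k)-\psi(b_k)]$. By (1), $\Delta=\Delta_0+O(R^4\mu/m)$, where
$$\Delta_0=-\sum a_kb_k-\frac{i\mu_3}2\sum(a_k^2b_k+a_kb_k^2).$$
Thus $|\Delta|\le CR^4(\rho(s,t)+\sqrt{\mu/m})$, and
$$\varphi_{s,t}-\varphi_s\varphi_t=\varphi_s\varphi_t\Delta_0+O\big((\rho^2+\mu/m)e^{-cR^2}\big).$$
Set $\alpha_k(t)=\mathbb E\nabla f(X_t)\cdot A_k(t)$ and $\beta_k(t)=\mathbb E\nabla^2f(X_t)[A_k(t),A_k(t)]$. The last identity becomes
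$$\operatorname{Cov}(f(X_s),f(X_t))=\Gamma(s,t)+O\big((\rho^2+\mu/m)\|F\|_*^2\big),$$
where
$$\Gamma(s,t)=\sum_k\Big[\alpha_k(s)\alpha_k(t)+\frac{\mu_3}2\big(\beta_k(s)\alpha_k(t)+\alpha_k(s)\beta_k(t)\big)\Big].$$

By (4), the error integrates to $O(m\mu\|F\|_*^2)$. Since $|\Gamma|\le C\|F\|_*^2$, extending its integral to the near pairs costs $O(m\|F\|_*^2)$. By (3), $\sum_k(\int w\alpha_k)^2\le Cm\|F\|_*^2$. The same bound holds for $\beta_k$, because $|\beta_k|\le C\|F\|_*/m$. Cauchy–Schwarz now gives
$$\iint w(s)w(t)\Gamma(s,t)\,ds\,dt=O(m\mu\|F\|_*^2).$$
The $O(m)$ near pairs contribute at most the last term of (10). ∎

For small $\tau>0$, let $k_\tau$ be a smooth even probability density supported in $[-\tau,\tau]$. Let $g_\tau\in C_c^\infty$ be even, with $0\le g_\tau(y)\le|y|$ and $g_\tau(y)=|y|$ for $\tau\le|y|\le1/\tau$. Put $F_\tau=k_\tau\otimes g_\tau$. Then $\|F_\tau-F_0\|_*\to0$ as $\tau\to0$. For fixed $\tau$, the rapid decay of $\hat F_\tau$ gives $\|\mathsf LF_\tau-F_\tau\|_\infty=O(1/m)$.

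**Lemma 6.** We have
$$\lim_{\tau\to0}\limsup_m\ \sup_{\nu,I}\ \mathbb E\Big(\int_Iw\,\mathsf L(F_0-F_\tau)(X_t)\,dt\Big)^2=0.$$

*Proof.* By (7), (8) and Minkowski's inequality, it suffices to bound
$$Y=\int_Jw\,\big[\kappa_\Lambda(P)|P'|-k_\tau(P)g_\tau(P')\big]$$
in $L^2$, uniformly over chords $J$. Let $N$ count the zeros of $P'$ on $J$. For large $m$ we have $|Y|\le C\min(1+N,m^{3/2})$. Lemma 1(a) gives $\mathbb EY^4\le C$, with $C$ independent of $\tau$.

Fix a small $\eta>0$. Consider the event that $|P|\ge\eta$ at the endpoints of $J$, and that on $J$
$$|P|+|P'|\ge\eta,\qquad|P'|+|P''|\le\eta^{-1/2}.$$
For large $m$, its complement has probability at most $C\sqrt\eta$. This follows from Markov's inequality and from (2), applied at the endpoints and on a net of mesh $\eta^{3/2}$.

On this event, the number of solutions of $P=y$ in $J$ is constant and $O_\eta(1)$ for $|y|\le\eta/2$. Each solution moves with speed at most $2/\eta$ as $y$ varies. So for $\tau<\eta/2$, both terms of $Y$ equal the weighted zero count up to $O_\eta(\tau+1/\Lambda)$. Hence $\mathbb EY^2\le C_\eta(\tau+1/\Lambda)^2+C\eta^{1/4}$, and the lemma follows. ∎

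The next lemma passes from a fixed law to (B).

**Lemma 7.** For a fixed law $\xi$, let $p(K)=K^{-1}\mathbb E[|\xi|;|\xi|>K]$, so that $p(K)\le h(K)$. There is a centred variable $\eta$, coupled with $\xi$, such that
$$|\eta|\le K,\quad\mathbb P(\eta\ne\xi)\le2p(K),\quad\mathbb E\eta^4\le K^4h(K),\quad|\mathbb E\eta^2-1|\le\mathbb E[\xi^2;|\xi|>K].$$
If $K\to\infty$ and $K=o(\sqrt m)$, then $\eta/\|\eta\|_2$ satisfies (B).

*Proof.* Let $a=\mathbb E[\xi;|\xi|\le K]$, so $|a|\le Kp(K)$. Start from $\xi1_{|\xi|\le K}$. Independently, with probability $|a|/(K+|a|)$, replace it by $-K\operatorname{sgn}a$. The result is centred, and the four bounds follow directly. Finally, $\eta\to\xi$ in probability and the second moments converge, which gives uniform integrability. ∎

Define
$$\tilde F_\tau(x,y)=\alpha_D^{-1}\operatorname{avg}_\nu F_\tau(x,\nu\cdot y),\qquad S_\tau=\int w\,\tilde F_\tau(P,\nabla P).$$
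The function $\tilde F_\tau$ is even and bounded, with bounded derivatives of all orders.

**Proposition 8.** Under (B), and also for any fixed law with $\mu<\infty$,
$$\lim_{\tau\to0}\limsup_m\frac1{m\mu}\mathbb E\big|(Z-\mathbb EZ(G))-(S_\tau-\mathbb ES_\tau(G))\big|^2=0 .$$

*Proof.* Let $z_{m,\tau}$ be the expectation of $\alpha_D^{-1}\operatorname{avg}_\nu T(\mathsf L(F_0-F_\tau))$ for Gaussian coefficients. Under (B), combine (6), Proposition 2 and Lemmas 5 and 6. Since $\mu^2=o(m\mu)$, they give
$$\lim_{\tau\to0}\limsup_m(m\mu)^{-1}\mathbb E|Z-S_\tau-z_{m,\tau}|^2=0.\tag{11}$$

For a fixed law with $\mu<\infty$, choose $K=o(\sqrt m)$ with $K\to\infty$ and $K^{-4}\mathbb E[\xi^4;|\xi|>K]=o(m^{-2})$. In Lemma 7, all $m$ coefficients are then unchanged outside an event of probability $o(1/m)$. Both $Z$ and $S_\tau$ are $O_\tau(m)$, so this event costs $o(m)$ in mean square.

We also have $\mathbb E\eta^4\le\mu$ and $\|\eta\|_2=1+o(1/m)$. Dividing the coefficients by $\|\eta\|_2$ leaves $Z$ unchanged and changes $S_\tau$ by $o(1)$ in $L^2$. So (11) holds for this law.

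Applied to the Gaussian law, (11) lets us replace $z_{m,\tau}$ by $\mathbb EZ(G)-\mathbb ES_\tau(G)$. ∎

## 6. Limit theorems for the smooth functional

Fix $\tau$; constants may now depend on it. Regard $S=S_\tau$ as a function of $x\in\mathbb R^m$, and denote its partial derivatives by subscripts. Put $c_k^\tau=\frac12\mathbb ES_{kk}(G)$. Moving the two derivatives from $\tilde F_\tau$ onto $\gamma_t$ shows that
$$\sup_{m,k}|c_k^\tau-c_k|\to0\qquad(\tau\to0).\tag{12}$$

**Proposition 9.** (a) Theorem 4(a) holds with $Z,c_k$ replaced throughout by $S,c_k^\tau$.

(b) Under (B), $\mathbb E|S-\mathbb ES(G)-\sum c_k^\tau(\xi_k^2-1)|^2=O(m)+o(m\mu)$.

*Proof.* **Derivative bounds.** Every partial derivative of $S$ of order $j$ is $O(m^{1-j/2})$. By (H2) and (3),
$$|\nabla S|^2\le Cm,\quad\|\nabla^2S\|_{\rm op}\le C,\quad|\nabla S_{kk}|^2\le C/m,\quad|\nabla S_{kkk}|^2\le C/m^2.\tag{13}$$

Let $x$ have i.i.d. centred entries with variance $1$ and fourth moment $\mu$. Let $x^{(j)}$ be $x$ with its $j$-th entry set to $0$. For a scalar or vector function $H$, the Efron–Stein inequality and Taylor's formula give
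$$\operatorname{Var}H\le\sum_j\mathbb E|H(x)-H(x^{(j)})|^2\le C\sum_j\mathbb E|\partial_jH|^2+C\mu\sum_j\sup|\partial_j^2H|^2.\tag{14}$$

By the classical Lindeberg bound, each derivative of $\tilde F_\tau$, evaluated at $(P_x(t),\nabla P_x(t))$, has its Gaussian mean up to $O(\sqrt{\mu/m})$. For derivatives of odd order the Gaussian mean is zero. With (3), (13) and (14), this yields
$$\mathbb E(S_{kk}-2c_k^\tau)^2\le\frac{C\mu}m,\qquad\mathbb ES_{kkk}^2\le\frac{C\mu}{m^2},\qquad\sum_k(\mathbb ES_k)^2\le C\mu.\tag{15}$$
A superscript $\circ$ will denote evaluation at $x^{(k)}$. The first two bounds in (15) also hold for $S_{kk}^\circ$ and $S_{kkk}^\circ$. In addition, $|S_k-S_k^\circ|\le C|x_k|$.

**Part (b).** Let $H=S-\sum c_k^\tau x_k^2$. Then
$$H(x)-H(x^{(k)})=S_k^\circ x_k+(\tfrac12S_{kk}^\circ-c_k^\tau)x_k^2+O(|x_k|^3/\sqrt m).$$
The first inequality in (14) gives $\operatorname{Var}H\le C(m+\mu^2+\mathbb E\xi^6)=O(m)+o(m\mu)$. By (9), $\mathbb ES-\mathbb ES(G)=O(\mu)$. This proves (b).

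**Part (a): the Gaussian case.** Put $\tilde c_k=c_k^\tau+d_k$ and
$$W(x)=m^{-1/2}\Big(S(x)-\mathbb ES(G)+\sum d_k(x_k^2-1)\Big).$$
Since $\operatorname{Cov}(S(G),G_k^2)=2c_k^\tau$, we have
$$m\operatorname{Var}W(G)=\operatorname{Var}S(G)-2\sum(c_k^\tau)^2+2\sum\tilde c_k^2 .$$
Chatterjee's inequality [Ch, Theorem 2.2] bounds the total variation distance from $W(G)$ to the normal law with the same mean and variance by
$$\frac{2\sqrt5\,(\mathbb E|\nabla W|^4)^{1/4}(\mathbb E\|\nabla^2W\|_{\rm op}^4)^{1/4}}{\operatorname{Var}W(G)}\le\frac C{\sqrt m\operatorname{Var}W(G)} .$$
This suffices when $\operatorname{Var}W(G)\ge m^{-1/4}$. Otherwise both characteristic functions are $1+o(1)$.

**Part (a): interpolation.** Let the entries of $x$ have the mixture law $(1-\theta)\mathcal N(0,1)+\theta\operatorname{Law}(\xi)$, where $0\le\theta\le1$. Apply (14) to $S$, to $S_k$, to $\sum\tilde c_kS_k$ and to the vector $(S_k^2)_k$. For this vector, (13) gives $\sum_j|\partial_jH|^2\le Cm$ and $|\partial_j^2H|\le C$. Together with the estimates of the means above, we obtain
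$$\mathbb EW^2\le C,\quad\mathbb ES_k^2\le C,\quad\mathbb E\Big(\sum\tilde c_kS_k\Big)^2\le Cm,\quad\sum\mathbb ES_k^4\le Cm.\tag{16}$$

Let $g(y)$ be $y$, $y^2$ or $e^{i\lambda y}$, and put $\Phi(\theta)=\mathbb Eg(W(x))$. Let $\Delta_k(y)/\sqrt m$ be the change in $W$ when $x_k$ moves from $0$ to $y$. Then
$$\Phi'(\theta)=\sum_k\mathbb E\,(\mathbb E_{y\sim\xi}-\mathbb E_{y\sim\mathcal N(0,1)})\,g\big(W^\circ+\Delta_k(y)/\sqrt m\big).$$
Taylor's formula gives
$$\Delta_k(y)=S_k^\circ y+(\tfrac12S_{kk}^\circ+d_k)y^2+\tfrac16S_{kkk}^\circ y^3+O(y^4/m).$$
It also gives $\Delta_k(y)=S_k^\circ y+\tilde c_ky^2+r_k$, where
$$|r_k|\le|\tfrac12S_{kk}^\circ-c_k^\tau|y^2+C\min(y^2,|y|^3/\sqrt m).$$
By (15) and dominated convergence, $\mathbb Er_k^2\to0$ uniformly in $k$ and $\theta$.

Expand $g$ to second order at $W^\circ$. By (15) and (16), the first-order terms total
$$m^{-1/2}\sum_k\mathbb E\big[g'(W^\circ)\big(\mu_3S_{kkk}^\circ/6+O(1/m)\big)\big]=O(m^{-1/2}).$$
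Each remainder is at most $Cm^{-1}\Delta_k^2\min(1,|\Delta_k|/\sqrt m)$, and $|\Delta_k|\le|S_k^\circ y|+Cy^2$. So, for either law of $y$, the remainders total at most
$$Cm^{-3/2}\sum_k\mathbb E|S_k^\circ|^3+C\,\mathbb E\,y^4\min(1,y^2/\sqrt m)=o(1).$$
The second-order terms total
$$\frac1{2m}\sum_k\mathbb E\Big[g''(W^\circ)\big(2\mu_3\tilde c_kS_k^\circ+(\mu-3)\tilde c_k^2\big)\Big]+o(1).$$

Now $S_k=S_k^\circ+x_kS_{kk}^\circ+O(x_k^2/\sqrt m)$, and $x_k$ is centred and independent of $x^{(k)}$. We may therefore replace $S_k^\circ$ by $S_k$, and then $W^\circ$ by $W$, at total cost $O(m^{-1/2})$. By (16), the term containing $\mu_3$ is then $O(m^{-1/2})$. Hence, uniformly in $\theta$,
$$\Phi'(\theta)=\frac{\mu-3}{2m}\Big(\sum\tilde c_k^2\Big)\,\mathbb Eg''(W)+o(1).$$

The choices $g(y)=y$ and $g(y)=y^2$ give the mean and the variance. For $g(y)=e^{i\lambda y}$ we get
$$\Phi(1)=\Phi(0)\exp\Big(-\frac{\lambda^2(\mu-3)}{2m}\sum\tilde c_k^2\Big)+o(1).$$
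With the Gaussian case, this proves (a). ∎

## 7. Proof of Theorem 4

**Part (a).** Combine Proposition 9(a) with (12) and Proposition 8, applied both to $\xi$ and to the Gaussian law. Let $m\to\infty$ and then $\tau\to0$.

**Part (b).** The function $h$ is continuous and decreases strictly from $\infty$ to $0$. It satisfies $h(ja)\le h(a)/j$ for $j\ge1$. We have
$$a^2h(a)=\mathbb E\min(\xi^4/a^2,a|\xi|)\to0\qquad(a\to\infty),$$
because the minimum is at most $\xi^2$. Also $a^4h(a)\to\mathbb E\xi^4=\infty$. Hence $b_m/m\to0$ and $b_m/\sqrt m\to\infty$.

Fix $j\ge1$ and apply Lemma 7 with $K=j\sqrt{b_m}$. All coefficients are unchanged with probability at least $1-2/j$. Put $\varsigma=\|\eta\|_2$, so that $\varsigma\to1$. The law of $\eta/\varsigma$ satisfies (B), and its fourth moment is $O_j(b_m^2/m)$. Propositions 8 and 9(b), together with (12) and $\sum(c_k-\bar c_k)^2=o(m)$, give
$$Z(\eta)-\mathbb EZ(G)-\sum\bar c_k(\eta_k^2/\varsigma^2-1)=o(b_m)\quad\text{in }L^2 .$$
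The sum is $O_j(b_m)$ in $L^2$, and $\sum\bar c_k=O(1)$. So we may replace $\varsigma$ by $1$. Letting $j\to\infty$ proves the expansion.

Now suppose that $\liminf m^{-1}\sum\bar c_k^2>0$ and that $(Z-z_m)/\sqrt m$ is tight. Let $(\xi_k')$ be an independent copy of the coefficients. The expansion shows that $b_m^{-1}\sum\bar c_k(\xi_k^2-\xi_k'^2)\to0$ in probability. The characteristic function of this sum lies between $0$ and
$$\exp\Big(-\sum_k\mathbb E\big[1-\cos\big(\lambda\bar c_k(\xi^2-\xi'^2)/b_m\big)\big]\Big).$$
So the exponent tends to $0$ uniformly for $\lambda\in[0,1]$. Integrating in $\lambda$ gives $m\,\mathbb E\min((\xi^2-\xi'^2)^2/b_m^2,1)\to0$. Restrict to the event $\xi'^2\le2$ and use $m/b_m^2\to0$. We obtain
$$m\,\mathbb E\min(\xi^4/b_m^2,1)\to0.\tag{17}$$

Since $h(a)=o(a^{-2})$, there are arbitrarily large $a$ with $h(4a)\le h(a)/8$. For such $a$,
$$\mathbb E[|\xi|/a;|\xi|>4a]\le4h(4a)\le h(a)/2,$$
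and hence $h(a)\le8\,\mathbb E\min(|\xi/a|^4,1)$. Choose $m$ in our sequence with $\frac12\le mh(a)\le1$. Then $b_m\le a^2$, so the left side of (17) is at least $1/16$. This is a contradiction. ∎

## 8. Proofs of Theorems 1–3

We need two Gaussian facts. First, let $\gamma$ have covariance $\operatorname{diag}(1,\lambda\,\mathrm{Id})$, and put $\mathcal I=\int|y|\gamma(0,y)\,dy$. Then $\mathcal I$ is proportional to $\sqrt\lambda$, so the heat equation and symmetry give
$$\int|y|\,\nabla^2\gamma(0,y)\,dy=\mathcal I\operatorname{diag}\big(-1,(D\lambda)^{-1}\mathrm{Id}\big).\tag{18}$$

Second, put $Y_t=(P_G(t),\nabla P_G(t))$. Then
$$|\operatorname{Cov}(\tilde F_\tau(Y_s),\tilde F_\tau(Y_t))|\le C_\tau\|\operatorname{Cov}(Y_s,Y_t)\|^2.\tag{19}$$
Indeed, the covariance on the left is a bounded function of the cross-covariance matrix. It is smooth near $0$ and vanishes at $0$. It is also even, because $\tilde F_\tau$ is even.

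### Proof of Theorem 3

Use the functions $\sqrt2\cos(k\cdot t/n)$ and $\sqrt2\sin(k\cdot t/n)$ on $\mathbb T=(\mathbb R/2\pi n\mathbb Z)^D$. Let $\Omega$ be a cube of side $O(n)$. Choose $w$ whose translates by $2\pi n\mathbb Z^D$ sum to $1$. Then $Z=n^{D-1}\mathcal V_n$.

Hypothesis (H1) is clear, and (H2) follows from Parseval's identity. The covariance function $K_n$ converges locally uniformly, with all derivatives, to the Fourier transform $K_\infty$ of the uniform law on the unit ball. This gives (H3). Almost every coordinate line has at most $2n$ zeros per period. Projecting the zero set onto the coordinate hyperplanes then gives (H4).

By (18) and Rice's formula $\mathbb EZ(G)=|\mathbb T|\,\mathcal I$, each coefficient of frequency $k$ has
$$c_k=\frac{\mathbb EZ(G)}{2m}\Big(\frac{|k|^2}{\lambda_n^2}-1\Big).$$
In particular $\sum c_k=0$. On the unit ball, $|x|^2$ and $|x|^4$ have means $D/(D+2)$ and $D/(D+4)$. Hence
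$$\frac{m\sum c_k^2}{(\mathbb EZ(G))^2}\to\frac1{D(D+4)} .$$
If $\mu<\infty$, Parseval's identity and a Taylor expansion give
$$n^{D-1}(\mathcal R_n-\bar{\mathcal V}_n)=\sum c_k(\xi_k^2-1)+O_{\mathbb P}(1),$$
where the sum is over all $m$ coefficients.

Apply Theorem 4(a) with $d_k$ an arbitrary fixed multiple of $c_k$, and Theorem 4(b) with $\bar c_k=c_k$. The ratio $\mathbb EZ(G)/m$ has a positive limit. By the Cramér–Wold device, it only remains to show that $v_m$ has a positive limit.

*Existence of the limit.* Parseval's identity gives $\int_{\mathbb T}|\partial^jK_n|^2\to\int_{\mathbb R^D}|\partial^jK_\infty|^2$ for every multi-index $j$. With local convergence, this shows that the tails of these integrals are uniformly small. By (19), $\operatorname{Var}S_\tau(G)/m$ converges for each $\tau$. By Proposition 8, $\operatorname{Var}Z(G)/m$ converges too, and so does $v_m$.

*Positivity.* Fix a small $\varepsilon>0$. There are at least $c_\varepsilon m^3$ sets of four distinct frequencies with $k_1+k_2=k_3+k_4$, $|k_i|\le\varepsilon n$ and positive first coordinates. For each set, $\prod_i\cos(k_i\cdot t/n)$ has average at least $1/8$.

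As $\tau\to0$, we have $\int\tilde F_\tau\,\partial_x^4\gamma\to3\mathcal I$. The gradients of the four cosines are $O(\varepsilon)$. So, for small $\tau$, the corresponding cosine coefficients satisfy
$$\mathbb E\big[S_\tau(G)G_{k_1}G_{k_2}G_{k_3}G_{k_4}\big]=\mathbb E\,\partial_{k_1}\partial_{k_2}\partial_{k_3}\partial_{k_4}S_\tau(G)\ge\frac{|\mathbb T|}{m^2}(\mathcal I-C\varepsilon)\ge\frac cm,$$
with constants independent of $\tau$.

These monomials and the variables $(G_k^2-1)/\sqrt2$ form an orthonormal family. Bessel's inequality gives $\operatorname{Var}S_\tau(G)-2\sum(c_k^\tau)^2\ge cm$. By Proposition 8 and (12), $\lim v_m>0$. ∎

For $D=1$, the Gaussian variance of [GW] gives $\lim v_m=c_G/2-2/15$. Thus $c_G>4/15$.

### Proofs of Theorems 1 and 2

Put $t=n\theta$. For (T) and (C), use the functions $\sqrt2\cos(kt/n)$ and, in (T), $\sqrt2\sin(kt/n)$.

For (O), choose polynomials $q_n$ of degree at most $n$ such that $q_n(\cos\theta)\to\sqrt2/a(\theta)$ uniformly on $\Theta'$. Use the functions $e_{k+1}(t)=(q_np_k)(\cos(t/n))$. For large $n$, the factor $q_n$ does not change the zeros in $\Theta'$.

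Let $\Omega$ be the union of the cells in $n\Theta$ at distance at least $L_0$ from its endpoints, where $L_0$ is a large constant. Take $w=1$ on $\Omega$ except within distance $2$ of its endpoints. Then $\int w=\pi\ell m+O(1)$. Hypothesis (H4) follows from the degree bound. Let $K(s,t)$ be the covariance kernel of $P$.

*Models (T) and (C).* Here (H1) and (H2) are immediate. Let $r_n(t)=n^{-1}\sum_{k\le n}\cos(kt/n)$. Then $K(s,t)=r_n(s-t)$ in (T), and $K(s,t)=r_n(s-t)+r_n(s+t)$ in (C). Summation by parts gives
$$|r_n^{(j)}(t)|\le\frac{C_j}{1+\operatorname{dist}(t,2\pi n\mathbb Z)} .$$
Also $r_n(t)\to\sin t/t$ locally uniformly with all derivatives. The limit has a spectral density, so (H3) holds once $L_0$ is large.

*Model (O).* The polynomials $q_np_k$ with $k\le n+1$ have degree at most $2n+1$. They are uniformly bounded on $[x_0,x_1]=\cos\Theta'$. For $\theta\in\Theta$ and $z\in\mathbb C$, the Green function of the complement of this interval is $O(|z|)$ at $\cos(\theta+z)$. The Bernstein–Walsh inequality therefore gives (H1).

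A polynomial $Q$ of degree $d$ satisfies
$$\int_{x_0}^{x_1}(x-x_0)(x_1-x)Q'^2\le d(d+1)\int_{x_0}^{x_1}Q^2,$$
as its Legendre expansion shows. Together with orthonormality and the lower bound on the measure, this gives (H2).

The Szegő asymptotics give
$$e_{k+1}(n\theta+z)=\sqrt2\cos\big(k\theta+\phi(\theta)+kz/n\big)+o(1)$$
as $k,n\to\infty$ with $k\le n$. This is uniform for $\theta\in\Theta$ and bounded real $z$. By (H1) and Vitali's theorem, it may be differentiated in $z$. Summing over $k$ gives $K(t+z,t+z')\to\sin(z-z')/(z-z')$ with all derivatives, uniformly in $t\in\Omega$. This proves (H3).

Finally, the Christoffel–Darboux formula writes $K(s,t)$ as a bounded multiple of
$$\frac{e_{m+1}(s)e_m(t)-e_m(s)e_{m+1}(t)}{m\,(\cos(s/n)-\cos(t/n))}.$$
Differentiating this expression gives $\rho(s,t)\le C/(1+|s-t|)$.

*The constants.* Theorem 4 now applies to all three models. By Lemma 1(a) and the bound $N_n=O(n)$, the difference $N_n-Z$ is bounded in $L^2$.

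In each model, the kernel converges locally to $\sin(s-t)/(s-t)$ outside a set of base points of measure $o(m)$. The decay bounds above give
$$\lim_{L\to\infty}\limsup_m\frac1m\iint_{\Omega^2\cap\{|s-t|>L\}}\rho^2=0 .$$
By (19), $\operatorname{Var}S_\tau(G)/|\Omega|$ has a limit that depends neither on the model nor on $\Theta$. By Proposition 8, the same is true of $\operatorname{Var}Z(G)/|\Omega|$. The whole-circle result of [GW] identifies this limit as $c_G/2\pi$. Hence
$$\operatorname{Var}Z(G)/m\to c_G\ell/2 .$$

Now apply (18) with $\lambda=1/3$ and $\mathcal I=1/(\pi\sqrt3)$. By the Riemann–Lebesgue lemma, as $k,m\to\infty$,
$$c_k=\frac1{2\pi\sqrt3\,m}\int w\,(3e_k'^2-e_k^2)+o(1)=\bar c_k+o(1),\qquad\bar c_k=\frac{\ell}{2\sqrt3}\Big(\frac{3k^2}{m^2}-1\Big).$$
We have $\sum\bar c_k=O(1)$ and $m^{-1}\sum\bar c_k^2\to\ell^2/15$.

Theorem 4(a) with $d_k=0$ gives Theorem 1. The variance is positive because $\sigma^2\ge\frac\ell2(c_G-\frac4{15})$. Theorem 4(b) gives Theorem 2(a).

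In Theorem 2(b), the standard description of domains of attraction [F, §XVII.5] gives
$$m\tilde b_m^{-2}\,\mathbb E[\xi^4;\xi^2\le\tilde b_m]+m\tilde b_m^{-1}\,\mathbb E[\xi^2;\xi^2>\tilde b_m]=O(1).$$
Thus $m\,h(\tilde b_m^{1/2})=O(1)$, and so $b_m=O(\tilde b_m)$. By Theorem 4(b),
$$N_n-\bar N_n=\sum\bar c_k(\xi_k^2-1)+o_{\mathbb P}(\tilde b_m).$$
The partial sum process of $(\xi_k^2-1)/\tilde b_m$ converges to $L$ in the Skorokhod space [Sk]. Summation by parts gives the stated limit. ∎
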